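\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ann}{\mathbb{A}}

\title{Finite presentations and Koszulness for skein algebras of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kauffman-bracket skein algebra of every compact oriented surface, over every ground ring, has an explicit finite quadratic presentation, is Koszul, and has a Poincar\'e--Birkhoff--Witt basis. This extends Korinman's theorems on stated skein algebras to surfaces without boundary arcs. We also give finite presentations whose relations are products of two curves crossing at most four times and, over $\mathbb{Q}(A)$, a presentation on the $2g+1$ Humphries curves with $O(g^5)$ relations.
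\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{Skein algebras and their presentations}}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $p\geq0$ boundary circles, let $\kk$ be a nonzero commutative ring and let $A\in\kk^\times$. We study the Kauffman-bracket skein algebra $\Sk=\Sk_A(\Sigma)$. It is finitely generated \cite{Bu}, and describing it over $\ZZ[A^{\pm1}]$ is Problem 1.92(J) of \cite{Kir}.

Korinman \cite{Kor} gave finite presentations for the \emph{stated} skein algebras of connected punctured surfaces with at least one boundary arc. He proved that these algebras are Koszul and have Poincar\'e--Birkhoff--Witt (PBW) bases. His method cuts diagrams at the boundary arcs. It therefore leaves out the algebras $\Sk_A(\Sigma)$, which belong to the closed punctured surfaces of his terminology.

For those, explicit presentations are known for some small surfaces, see for instance \cite{BP,CL,Art}. The best general result is due to Chen \cite{Chen}: if $A^2+A^{-2}$ is invertible, the relations among certain curves are generated by those of degree at most six supported in small subsurfaces. Santharoubane \cite{San} conjectured a presentation over $\mathbb{Q}(A)$ with a linear number of generators, which Guu \cite{Guu} disproved for $g\geq3$.

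\vspace{2mm}
Our first result removes the need for a boundary arc from Korinman's theorems. We fix a pants decomposition arranged in a chain, and a dual curve for each of its curves. The generating set $\GG$ consists of the nonempty multicurves whose intersection numbers with these curves obey bounds independent of $\Sigma$. In particular, a generator meets each pants curve at most twice. A condition on Dehn--Thurston coordinates singles out the \emph{normal} pairs of generators. Each other pair gives a \emph{straightening relation}, of degree two, computed from Kauffman state sums. See Section \ref{sec:pres} for the definitions.

\begin{theorem}\label{thm1}
For all $\Sigma$, $\kk$ and $A$, the algebra $\Sk_A(\Sigma)$ is presented by the finite set $\GG$ and the straightening relations. This inhomogeneous quadratic algebra is Koszul, and the words in $\GG$ all of whose consecutive pairs are normal form a PBW basis.
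\end{theorem}

The size of $\GG$ is at most exponential in $g+p$. Over $\ZZ[A^{\pm1}]$ this cannot be avoided (Proposition \ref{prop:lower}).

The relations can also be put in closed form. Call a pair $(a,b)$ of simple closed curves \emph{short} if its geometric intersection number $i(a,b)$ is at most $2$, or if $i(a,b)=4$ and a neighbourhood of $a\cup b$ is that of two ellipses meeting in four points of the plane. Its \emph{short relation} is $ab=ba$ if $i(a,b)=0$. Otherwise it equates $ab$ with its Kauffman state sum, each state being read as the product of its components, and a contractible component as $-A^2-A^{-2}$. Thus it is one of
\begin{gather*}
ab=Ac_++A^{-1}c_-,\qquad ab=A^2c_++A^{-2}c_-+d_1d_2+d_3d_4,\\
ab=A^2c_+c_+'+A^{-2}c_-c_-'+d_1+d_2,
\end{gather*}
or a sum of sixteen terms in a six-holed sphere. Let $|a|$ be the least number of crossings of $a$ with a fixed system of arcs cutting $\Sigma$ into a disc.

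\begin{theorem}\label{thm2}
There is an explicit integer $R_0$, independent of $\kk$ and $A$, such that for $R_0\leq R\leq\infty$ the algebra $\Sk_A(\Sigma)$ is presented by the non-contractible simple closed curves $a$ with $|a|\leq R$ and the short relations of the pairs with $|a|+|b|\leq R$.
\end{theorem}

For $R=\infty$ this presentation is invariant under the mapping class group. We deduce a corrected form of Santharoubane's conjecture.

\begin{theorem}\label{thm3}
Let $g\geq3$, $p\leq1$ and $\kk=\mathbb{Q}(A)$. Then $\Sk_A(\Sigma)$ is presented by the $2g+1$ Humphries curves and the $O(g^5)$ relations \textup{(H1)--(H4)} of Section \ref{sec:humphries}.
\end{theorem}

The ideas borrowed from earlier papers are listed in Section \ref{sec:comparison}.

\section{Finite presentations for skein algebras}\label{sec:pres}

\subsection{Definitions and first properties}

The module $\Sk$ is spanned by the isotopy classes of framed links in $\Sigma\times(0,1)$, modulo the relations $L_\times=AL_\infty+A^{-1}L_0$ and $L\sqcup\bigcirc=-(A^2+A^{-2})L$. The product is given by stacking. A \emph{curve} is an isotopy class of non-contractible simple closed curves, possibly peripheral. A \emph{multicurve} is a disjoint union of curves, possibly empty. The multicurves form a basis of $\Sk$ \cite{PS00,SW}. The \emph{terms} of an element are the multicurves with nonzero coefficient. We write $A^*$ for an unspecified power of $A$.

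If $d$ is a curve or a properly embedded arc and $\gamma$ is a term of a product $\alpha\beta$ of multicurves, then
\begin{equation}\label{eq:subadd}
i(\gamma,d)\leq i(\alpha,d)+i(\beta,d).
\end{equation}
Indeed, put $\alpha$ and $\beta$ in minimal position with $d$ and smooth their crossings.

For the sphere and the disc $\Sk=\kk$, and for the annulus $\Sk$ is the polynomial ring on the core. Theorems \ref{thm1} and \ref{thm2} are obvious in these cases, with $\GG$ empty or reduced to the core, and we exclude them from now on.

\subsection{Dehn--Thurston coordinates}

Let $\CC$ be the set of curves of a pants decomposition, including one curve parallel to each boundary circle. Choose disjoint annuli $\Ann_c=(\mathbb{R}/\ZZ)\times[0,1]$ with cores $c\in\CC$, which are collars when $c$ is peripheral. Their complement is a union of pairs of pants. The intervals $(0,\frac12)\times\{0\}$ and $(0,\frac12)\times\{1\}$ of $\partial\Ann_c$ are the \emph{windows}. For the torus, $\CC$ is a single curve, there is no pair of pants, and the two ends of $\Ann_c$ are glued.

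In a pair of pants $Y$ with boundary circles $\partial_1,\partial_2,\partial_3$, indexed modulo $3$, fix a hexagon having the three windows as alternate sides. For $i\neq j$, let $e_{ij}$ be the arc in the hexagon joining the windows of $\partial_i$ and $\partial_j$. Let $e_{ii}$ be the arc bounding a thin neighbourhood of $e_{i,i+1}\cup\partial_{i+1}$. There are four maximal families of disjoint arcs: $\{e_{12},e_{13},e_{23}\}$ and the three families $\{e_{ii},e_{ij},e_{il}\}$, where $\{i,j,l\}=\{1,2,3\}$.

If $n_1,n_2,n_3\geq0$ have even sum, there are unique multiplicities $x_{ij}\geq0$, supported on one of these families, with $n_i=2x_{ii}+x_{ij}+x_{il}$. The first family can be used exactly when the triangle inequalities hold, and $\{e_{ii},e_{ij},e_{il}\}$ exactly when $n_i\geq n_j+n_l$.

A vector $n\in\mathbb{N}^\CC$ is \emph{admissible} if it vanishes on peripheral curves and has even sum around each pair of pants. A \emph{type} is a choice of one family in each pair of pants, and $n$ has this type if the chosen families can be used for $n$. The vectors of a given type form a monoid, on which the $x_{ij}$ are additive.

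Let $n$ be admissible and let $t\in\ZZ^\CC$ satisfy $t_c\geq0$ whenever $n_c=0$. Define a multicurve $\gamma(n,t)$ as follows. In each pair of pants, draw a band of $x_{ij}$ parallel copies of each $e_{ij}$. If $n_c=0$, draw $t_c$ copies of $c$ in $\Ann_c$. If $n_c>0$, number the lifts of the endpoints to each side of $\mathbb{R}\times[0,1]$ increasingly by $\ZZ$, with $1,\dots,n_c$ in $(0,\frac12)$. Then join the $j$-th bottom point to the $(j+t_c)$-th top point by a segment.

\begin{theorem}[Dehn--Thurston; see \cite{PH,PS19}]
The map $(n,t)\mapsto\gamma(n,t)$ is a bijection onto the set of multicurves, and $n_c=i(\gamma(n,t),c)$.
\end{theorem}

We write $n(\gamma)$ and $t(\gamma)$ for the coordinates of $\gamma$.

\subsection{The generators}

We choose $\CC$ by prescribing its dual graph. Place the $g$ handles and the $p$ holes along a path, with one of them at each end. A hole gives a leg. A handle gives a loop if it is at an end, and a double edge otherwise. So $\CC$ consists of separating curves $z$, among them the peripheral ones, and of a pair $\mu_i,\mu_i'$ for each handle, with $\mu_i=\mu_i'$ for a loop or for the torus. Each pair of pants is bounded either by a triple $(z,\mu_i,\mu_i')$, or by a triple $(z,z',z'')$ with $z''$ peripheral.

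The \emph{chain coordinates} of an admissible vector $n$ are the integers
$$m_z=\tfrac12n_z,\qquad s_i=\tfrac12(n_{\mu_i}+n_{\mu_i'}),\qquad u_i=\tfrac12(n_{\mu_i}-n_{\mu_i'}).$$
They are subject only to $m_z\geq0$ and $|u_i|\leq s_i$, with $m_z=0$ for peripheral $z$ and $u_i=0$ if $\mu_i=\mu_i'$. The \emph{height} of $n$ is the largest of the $m_z$ and $s_i$. For vectors of height at most $1$, write $\nu\sqsubseteq\nu'$ if each nonzero chain coordinate of $\nu$ equals the corresponding coordinate of $\nu'$.

\begin{lemma}[Layers]\label{lem:layers}
An admissible vector $n$ of height at most $k$ is, in a unique way, a sum of admissible vectors $\nu_1\sqsubseteq\dots\sqsubseteq\nu_k$ of height at most $1$. Every type of $n$ is a type of each $\nu_j$. For $c\in\CC$, the set of $j$ with $(\nu_j)_c>0$ is an interval.
\end{lemma}

\begin{proof}
If a chain coordinate of $n$ is $v$, that of $\nu_j$ must be $\operatorname{sgn}(v)$ when $|v|\geq k+1-j$, and $0$ otherwise. This function of $v$ is odd and non-decreasing, so it preserves all inequalities $\pm v\leq\pm v'$ between chain coordinates. Admissibility is therefore preserved. So are the types: the triangle inequalities for $(z,\mu_i,\mu_i')$ read $m_z\leq s_i$ and $\pm u_i\leq m_z$, and those for $(z,z',z'')$ compare $m_z$ with $\pm m_{z'}$.

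As $j$ increases, $m_z$ can only pass from $0$ to $1$, and $(s_i,u_i)$ runs through a subsequence of $(0,0),(1,0),(1,\pm1)$, with repetitions. This gives the last assertion.
\end{proof}

To control the twists, we attach to each $c\in\CC$ a dual curve or arc $d_c$ and a function $\ell_c$ on multicurves.
\begin{itemize}
\item[(i)] Suppose that $\Ann_c$ lies between distinct pairs of pants $Y,Y'$. Renumber cyclically so that it is attached along $\partial_1$ in both, and let $c',c''\in\CC$ correspond to the two circles $\partial_2$. Let $d_c$ be the curve with $n_c=2$ and all other coordinates $0$. Put $\ell_c(\gamma)=\frac12\big(i(\gamma,d_c)+i(\gamma,c')+i(\gamma,c'')\big)$.
\item[(ii)] If $c$ is peripheral, there is only one pair of pants $Y$. Let $d_c$ be its arc $e_{11}$, extended across the collar. Put $\ell_c(\gamma)=\frac12\big(i(\gamma,d_c)+i(\gamma,c')\big)$.
\item[(iii)] If $c=\mu_i=\mu_i'$, let $d_c$ be the curve with $n_c=1$ and all other coordinates $0$. Put $\ell_c(\gamma)=i(\gamma,d_c)$.
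\end{itemize}

\begin{definition}
A multicurve $\gamma$ has \emph{level at most $k$} if $n(\gamma)$ has height at most $k$ and $\ell_c(\gamma)\leq6k$ for all $c\in\CC$. Let $F_k\subset\Sk$ be the span of these multicurves. The multicurves of level at most $1$ are called \emph{letters}, and $\GG$ is the set of nonempty letters.
\end{definition}

By \eqref{eq:subadd} we have $F_kF_l\subset F_{k+l}$.

\begin{lemma}[Range of the twists]\label{lem:range}
For $c\in\CC$ and $n$ of height at most $k$, there are integers $\kappa_c^\pm(n,k)\geq2k$, with sum at most $12k$, such that:
\begin{enumerate}
\item $\ell_c(\gamma(n,t))\leq6k$ if and only if $-\kappa^-_c(n,k)\leq t_c\leq\kappa_c^+(n,k)$;
\item $\kappa_c^+(n,k)=\kappa_c^-(n,k)$ if $n_c=0$;
\item $\kappa_c^\pm(n+n',k+k')=\kappa_c^\pm(n,k)+\kappa_c^\pm(n',k')$ if $n$ and $n'$ share a type.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (1) and (2) determine the integers, so we may compute with any type of $n$. Put $\gamma=\gamma(n,t)$ and consider first case (i).

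Draw $d_c\cap Y$ as the boundary of a very thin neighbourhood of the union of $\partial_2$ and the band along $e_{12}$. It crosses each copy of $e_{23}$ once, each copy of $e_{22}$ or $e_{33}$ twice, and no other arc. These numbers are minimal even if endpoints may slide along $\partial Y$, because $e_{11}$ cuts $Y$ into two annuli, one containing $\partial_2$ and the other $\partial_3$. Do the same in $Y'$, and put
$$\psi_Y=x_{23}+2x_{22}+2x_{33}+n_2,\qquad\psi=\psi_Y+\psi_{Y'}.$$
For $j=1,2$, let $\lambda_j$ be the number of points of $\gamma$ before the $j$-th point of $d_c$ in the bottom window of $\Ann_c$, minus the same number for the top window. Then $|\lambda_j|\leq n_c$, and $\psi,\lambda_1,\lambda_2$ are additive on the given type. The $j$-th segment of $d_c$ in $\Ann_c$ crosses $\gamma$ exactly $|t_c+\lambda_j|$ times. Hence
\begin{equation}\label{eq:count}
2\ell_c(\gamma)\leq\psi+|t_c+\lambda_1|+|t_c+\lambda_2|.
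\end{equation}

We claim that equality holds if $(t_c+\lambda_1)(t_c+\lambda_2)\geq0$. By the bigon criterion \cite{FM}, it suffices to exclude an innermost bigon $B$ between $\gamma$ and $d_c$. It cannot lie in a single annulus or pair of pants. So the boundaries of the annuli cut $B$ along some arcs. Each of these joins the two sides of $B$, since neither $\gamma$ nor $d_c$ has an inessential arc in any piece. The corners of $B$ therefore lie in two triangles.

By minimality neither triangle lies in a pair of pants, so both lie in $\Ann_c$, and their corners are crossings of segments joining the two ends of $\Ann_c$. Follow the oriented boundary of such a triangle, starting from its corner. Whether it starts along $\gamma$ or along $d_c$ depends only on the sign of $t_c+\lambda_j$, since a half-turn exchanges the upper and lower triangles at a crossing. But $\partial B$ leaves one corner along $\gamma$ and the other along $d_c$. This contradiction proves the claim.

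Next, each $n_i$ is at most $2k$ and $n_1+n_2+n_3\leq4k$, by the choice of $\CC$. We have
$$\psi_Y+n_1=2x_{12}+x_{13}+2x_{23}+2x_{11}+4x_{22}+2x_{33}.$$
This is at most $n_1+n_2+n_3$ if $x_{22}=0$, and equals $2n_2$ if $x_{22}>0$. So $\psi+2n_c\leq8k$. Moreover, $\psi_Y\equiv x_{12}$ modulo $2$, and exactly $x_{12}$ points of $\gamma$ lie between the two ends of $d_c\cap Y$. So $\psi+\lambda_1+\lambda_2$ is even. Put
$$\kappa_c^\pm(n,k)=6k-\tfrac12\big(\psi\pm(\lambda_1+\lambda_2)\big).$$
The bounds, (2) and (3) are now clear. The inequalities on $t_c$ in (1) say that $\psi+|2t_c+\lambda_1+\lambda_2|\leq12k$. If $(t_c+\lambda_1)(t_c+\lambda_2)\geq0$, then (1) follows from the claim. Otherwise the right side of \eqref{eq:count} is $\psi+|\lambda_1-\lambda_2|\leq8k$, and both conditions in (1) hold.

Case (ii) is the same, with $\psi=\psi_Y$ and $n_c=\lambda_j=0$. In case (iii), let $\Ann_c$ be attached along $\partial_1$ and $\partial_2$. Draw $d_c\cap Y=e_{12}$ beside the band of its copies. It crosses each copy of $e_{33}$ once, as it must, and no other arc. The same argument applies with $\lambda_1=\lambda_2$ and $\psi=2x_{33}\leq2k$, or $\psi=0$ for the torus.
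\end{proof}

So each $F_k$ has finite rank. For a letter, $(n_c,t_c)$ contributes at most $7+13+13$ choices, whence $|\GG|<33^{|\CC|}$. Here $|\CC|=3g-3+2p$, except for the torus.

\subsection{Relations among the generators}

A letter $y$ is \emph{full at $c$} if $t_c(y)$ equals $\kappa_c^+(n(y),1)$ or $-\kappa_c^-(n(y),1)$.

\begin{definition}\label{def:normal}
A pair $(x,y)$ of letters is \emph{normal} if $n(x)\sqsubseteq n(y)$ and, for each $c\in\CC$, one of the following holds:
\begin{itemize}
\item[(a)] $t_c(x)=0$;
\item[(b)] $t_c(x)=-1$ and $n_c(x)>0=n_c(y)$;
\item[(c)] $y$ is full at $c$, and $t_c(x)t_c(y)>0$ in case $n_c(x)n_c(y)>0$.
\end{itemize}
A word in the letters is \emph{normal} if all its consecutive pairs are normal.
\end{definition}

Let $M(xy,\gamma)$ be the coefficient of $\gamma$ in the Kauffman state sum of $xy$. We will see in Proposition \ref{prop:basis} that the restriction $M_0$ of $M$ to the normal pairs and to the multicurves of level at most $2$ is a square triangular matrix, with powers of $A$ on the diagonal.

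\begin{definition}
The \emph{straightening relation} of a non-normal pair $(x,y)\in\GG^2$ is
\begin{equation}\label{eq:straight}
xy=\sum_{(x',y')\text{ normal}}(MM_0^{-1})(xy,x'y')\;x'y',
\end{equation}
where the empty letter is read as $1$.
\end{definition}

These relations hold in $\Sk$, and their coefficients come from $\ZZ[A^{\pm1}]$.

\section{Proof of Theorem \ref{thm1}}

The proof has three steps. We compute the top terms of products, deduce that the normal words form a basis, and finally show that the straightening relations decrease a monomial order.

\subsection{Step 1: Top terms of products}

The \emph{weight} of a multicurve is $\sum_cn_c$, and the weight of a word is the sum of the weights of its factors. By \eqref{eq:subadd}, the terms of a word have at most its weight, and in case of equality their vector $n$ is the sum of those of the factors. For a word of weight $W$, the symbol $\equiv$ means equality modulo multicurves of weight less than $W$. Such congruences can be multiplied by multicurves on either side.

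\begin{lemma}\label{lem:top}
Let $\alpha=\gamma(n,t)$ and $\beta=\gamma(n',t')$, and let $1_c\in\ZZ^\CC$ be the basis vector at $c$.
\begin{enumerate}
\item If $n,n'$ share a type and no component of $\alpha$ or $\beta$ belongs to $\CC$, then $\alpha\beta\equiv A^*\gamma(n+n',t+t')$.
\item If $n_c>0$, each of $c\alpha$ and $\alpha c$ is congruent to an element $A^*\gamma(n,t+1_c)+A^*\gamma(n,t-1_c)$. If $n_c=0$, both equal $\gamma(n,t+1_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Draw $\alpha$ and $\beta$ so that, in each pair of pants, they are disjoint and together form the arc system of $n+n'$. All crossings then lie in the annuli, between strands that go monotonically from bottom to top. We may assume that the crossings have distinct heights.

Exactly one state keeps all the strands monotone. The twist in $\Ann_c$ is the algebraic intersection number with $\{0\}\times[0,1]$, so this state is $\gamma(n+n',t+t')$. Any other state has a crossing smoothed the other way. The horizontal circle through that crossing meets the state in $n_c+n_c'-2$ points, so the weight drops.

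(2) Let $n_c>0$. The two states in which all the strands turn the same way along $c$ are $\gamma(n,t\pm1_c)$. In any other state, two adjacent crossings are smoothed in opposite ways. This creates a returning arc in $\Ann_c$ and lowers the weight. The case $n_c=0$ is clear.
\end{proof}

Let $w=x_1\cdots x_k$ be a word of multicurves sharing a type, and put $n=\sum_jn(x_j)$. Let $E_c$ be the sum of the $t_c(x_j)$ over the $j$ with $n_c(x_j)>0$, and let $f_c$ be the sum of the other $t_c(x_j)$. Then
\begin{equation}\label{eq:word}
w\equiv\sum A^*\gamma(n,t).
\end{equation}
The sum is over the choices of $f_c$ signs for each $c$ with $n_c>0$. For such $c$, the twist $t_c$ is $E_c$ plus the sum of these signs, while $t_c=f_c$ if $n_c=0$. For $k=2$, pull the components of $x_1$ belonging to $\CC$ to the left and those of $x_2$ to the right, then apply the two parts of Lemma \ref{lem:top} in turn. The general case follows by induction.

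Order the integers by
$$0\prec-1\prec1\prec-2\prec2\prec\cdots.$$
Write $\gamma'<\gamma$ if $\gamma'$ has smaller weight, or if $\gamma'\neq\gamma$, $n(\gamma')=n(\gamma)$ and $t_c(\gamma')\preceq t_c(\gamma)$ for all $c$. Let $\gamma(w)$ be the multicurve $\gamma(n,t)$ with $t_c=E_c+f_c$ if $E_c\geq0$, and $t_c=E_c-f_c$ if $E_c<0$. By \eqref{eq:word},
\begin{equation}\label{eq:lead}
w=A^*\gamma(w)+(\text{a combination of multicurves }<\gamma(w)).
\end{equation}

\subsection{Step 2: The normal words form a basis}

The letters of a normal word share a type by Lemma \ref{lem:layers}, so \eqref{eq:lead} applies to it.

\begin{proposition}\label{prop:basis}
The map $w\mapsto\gamma(w)$ is a bijection from the normal words of length $k$ in the letters onto the multicurves of level at most $k$. These words form a basis of $F_k$, and a multicurve $\gamma\in F_k$ is a combination of those with $\gamma(w)\leq\gamma$.
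\end{proposition}

\begin{proof}
A word of length $k$ lies in $F_k$, so the second sentence follows from the first and \eqref{eq:lead}.

Fix $n$ of height at most $k$. The normal words $x_1\cdots x_k$ with $n(\gamma(w))=n$ have $n(x_j)=\nu_j$, the layers of $n$. The remaining conditions concern each $c\in\CC$ separately. Fix $c$ and put
$$t_j=t_c(x_j),\qquad\kappa_j^\pm=\kappa_c^\pm(\nu_j,1),\qquad J=\{j:(\nu_j)_c>0\}.$$
By Lemmas \ref{lem:layers} and \ref{lem:range}, $J$ is an interval, $\kappa_j^+=\kappa_j^-$ for $j\notin J$, and $\sum_j\kappa_j^\pm=\kappa_c^\pm(n,k)$. We must show that $t_c(\gamma(w))$ takes each allowed value exactly once.

Given positive capacities $\kappa_j$, call a sequence of integers $0\leq r_j\leq\kappa_j$ \emph{greedy} if $r_j>0$ implies $r_{j+1}=\kappa_{j+1}$ for $j<k$. Each integer in $[0,\sum\kappa_j]$ is the sum of exactly one greedy sequence.

If $J$ is empty, Definition \ref{def:normal} says that $(t_j)$ is greedy for $(\kappa_j^+)$, and we are done. Otherwise let $j_0=\max J$. Alternative (b) can occur only for the pair $(x_{j_0},x_{j_0+1})$. By (a) and (c), every nonzero $t_j$ with $j\in J$ has the sign of $t_{j_0}$, which is then nonzero.

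If $t_{j_0}\geq0$, the conditions say that $(t_j)$ is greedy for $(\kappa_j^+)$, and $t_c(\gamma(w))=\sum t_j$. This gives each value in $[0,\kappa_c^+(n,k)]$ once.

If $t_{j_0}<0$, put $r_{j_0}=|t_{j_0}|-1$ and $r_j=|t_j|$ for $j\neq j_0$. The conditions say that $(r_j)$ is greedy for the capacities $\kappa_j^-$, with $\kappa_{j_0}^-$ replaced by $\kappa_{j_0}^--1\geq1$. Here $t_c(\gamma(w))=-1-\sum r_j$. This gives each value in $[-\kappa_c^-(n,k),-1]$ once.
\end{proof}

The pair $(\emptyset,y)$ is always normal, and $(x,\emptyset)$ is normal only if $x=\emptyset$. So empty letters occur only at the beginning of a normal word. Hence the normal words in $\GG$ of length at most $k$ form a basis of $F_k$, and $(F_k)$ is the filtration by word length in $\GG$.

\subsection{Step 3: Straightening and Koszulness}

Choose a total order on the letters in which $x'$ precedes $x$ whenever $n(x')\sqsubseteq n(x)$ and $n(x')\neq n(x)$, or $n(x')=n(x)$ and $x'<x$. Order words by length, then by weight, then lexicographically. This is a well-order compatible with concatenation.

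\begin{proposition}\label{prop:straight}
If $(x,y)$ is not normal, then $xy$ is a combination of smaller normal words of length two in the letters.
\end{proposition}

\begin{proof}
By induction, it suffices to write $xy$ as a combination of smaller words of length two. By Proposition \ref{prop:basis}, the multicurves in $F_2$ of smaller weight than $xy$ are such combinations. So we may work with congruences.

Suppose that $n(x)\not\sqsubseteq n(y)$. By Proposition \ref{prop:basis}, $xy$ is congruent to a combination of normal words $x'y'$ such that $n(x')\sqsubseteq n(y')$ are the layers of $n(x)+n(y)$. The nonzero chain coordinates of $n(x')$ are the common nonzero ones of $n(x)$ and $n(y)$. Thus $n(x')\sqsubseteq n(x)$ and $n(x')\sqsubseteq n(y)$. The latter forces $n(x')\neq n(x)$, so $x'$ precedes $x$.

Suppose now that $n(x)\sqsubseteq n(y)$ and that (a), (b), (c) all fail at some $c$. Write $[v,v']$ for the product obtained from $xy$ by changing the two twists at $c$ to $v$ and $v'$. Let $xy=[t,t']$. Then $t\neq0$, and we put $\varepsilon=\operatorname{sgn}t$. Lemma \ref{lem:top} gives
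$$
[t,t']\equiv\begin{cases}
[t-1,t'+1]&\text{if }n_c(x)=n_c(y)=0,\\
A^*[t-\varepsilon,t'+\varepsilon]&\text{if }n_c(x)>0,\ n_c(y)>0,\\
A^*[t-1,t'+1]+A^*[t-1,t'-1]&\text{if }n_c(x)=0<n_c(y),\\
A^*[t-\varepsilon,t'+1]-A^*[t-2\varepsilon,t']&\text{if }n_c(x)>0=n_c(y).
\end{cases}
$$
For the second line, pull out the components belonging to $\CC$ as in Step 1 and use part (1). For the other lines, move one copy of $c$ from one factor to the other and use part (2).

All the factors on the right are letters. Indeed, $y$ is not full at $c$, except possibly in the second line when $tt'<0$, and then $t'+\varepsilon$ is closer to $0$ than $t'$. Also, the range of $t$ contains $[-2,2]$ when $n_c(x)>0$. Finally, each new first twist is $\prec t$; in the last line this uses $t\neq-1$. So the words on the right are smaller than $xy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Propositions \ref{prop:basis} and \ref{prop:straight}, the right side of \eqref{eq:straight} involves only words in $\GG$ smaller than $xy$. So the normal words span the algebra defined by $\GG$ and these relations. Their images form a basis of $\Sk$, hence this algebra is $\Sk$ and the normal words form a PBW basis. The same argument shows that $B=\bigoplus F_k/F_{k-1}$ is the quadratic algebra defined by the degree two parts of \eqref{eq:straight}.

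Koszulness now means that $\operatorname{Tor}_i^B(\kk,\kk)$ is concentrated in degree $i$. Priddy's argument \cite{Pri} proves this over any ring, as follows. In degree $k$, the reduced bar complex of $B$ has a basis of words $w$ of length $k$ in $\GG$, cut at a set of positions that contains all the non-normal ones. The differential removes cuts. Removing a normal cut preserves $w$, and removing a non-normal cut produces smaller words.

Filter the complex by $w$. The graded piece of $w$ is, up to a shift, the augmented chain complex of the simplex on the set of normal positions of $w$. It is acyclic unless that set is empty, in which case it is concentrated in homological degree $k$.
\end{proof}

\section{Presentations by simple closed curves}

\subsection{A surgery on curves}

\begin{lemma}\label{lem:surgery}
Let a simple closed curve $a$ meet a simple closed curve or arc $b$ transversally in $N$ points. Let $\eta\subset b$ be an arc joining $k+1$ consecutive intersection points. Assume that $k=1$ and their signs agree, or that $k=2$ and their signs alternate. Then there are simple closed curves $a_1,a_2$, crossing $k$ times, such that:
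\begin{enumerate}
\item $a_1\cup a_2$ runs once along $a$ and twice along $\eta$;
\item $a_j$ meets $b$ in $N_j\geq1$ points, with $N_1+N_2=N$; if $k=2$ and the ends of $\eta$ are also consecutive on $a$, then $N_1=1$;
\item the product of $a_1$ and $a_2$, in either order, is $A^*a+\rho$, where $\rho$ is a combination of crossingless diagrams which agree with $a$ away from $\eta$ and meet $b$ in at most $N-2$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a thin rectangle around $\eta$, with $\eta$ vertical. The curve $a$ crosses it in horizontal strands $l_jr_j$, for $0\leq j\leq k$. If $k=1$, the rest of $a$ joins $r_0$ to $l_1$ and $r_1$ to $l_0$. If $k=2$, then up to exchanging left and right it joins $r_0$ to $r_1$, $l_1$ to $l_2$, and $r_2$ to $l_0$.

Replace the strands by the chords $l_0r_k$ and $l_jr_{j-1}$ for $1\leq j\leq k$. The result has two simple components: $a_1$, which contains $l_0r_k$, and $a_2$. They satisfy (1) and (2). One state of their product restores the horizontal strands. In each other state at most $k-1$ strands cross the rectangle from left to right, which gives (3).
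\end{proof}

A contractible $a_j$ is read below as the scalar $-A^2-A^{-2}$.

\subsection{Proof of Theorem \ref{thm2}}

Let $r=\dim H_1(\Sigma;\ZZ/2)$. Cut $\Sigma$ into a disc along $r$ disjoint arcs if $p>0$, and along $r$ loops meeting only at a base point if $p=0$. The \emph{length} $|a|$ of a curve is the least number of crossings of a simple representative with these \emph{cutting arcs}. The length of a multicurve is the sum of the lengths of its components. Only finitely many multicurves have a given length. Stacking shortest representatives shows that the terms of $\alpha\beta$ have length at most $|\alpha|+|\beta|$.

Let $\mathcal{A}_R$ be the algebra presented in Theorem \ref{thm2}, with generators $X_a$. For a multicurve $\gamma$ with $|\gamma|\leq R$, let $\sigma(\gamma)\in\mathcal{A}_R$ be the product of the generators attached to its components, which commute. Extend $\sigma$ linearly.

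\begin{proposition}\label{prop:mult}
Let $N\geq1$. If $\alpha,\beta$ are multicurves with $i(\alpha,\beta)\leq N$ and $N^4(|\alpha|+|\beta|)\leq R$, then $\sigma(\alpha)\sigma(\beta)=\sigma(\alpha\beta)$.
\end{proposition}

\begin{proof}
The identity is clear for disjoint multicurves of total length at most $R$. So assume that $i(\alpha,\beta)=N$, and use induction on $N$ and then on the number of components.

If $\alpha$ is disconnected, write $\alpha=a\sqcup\alpha'$ with $i(a,\beta)<N$. Then $\sigma(\alpha')\sigma(\beta)=\sigma(\alpha'\beta)$ by induction. Each term $\gamma$ of $\alpha'\beta$ has $i(a,\gamma)<N$ by \eqref{eq:subadd}, so $X_a\sigma(\alpha'\beta)=\sigma(\alpha\beta)$. A disconnected $\beta$ is treated likewise. It remains to consider a pair $(a,b)$ of curves which is not short. In particular $N\geq3$.

Take shortest representatives. Exchanging the sides of an innermost bigon preserves the isotopy classes and the total number of crossings with the cutting arcs. So we may also assume that $a$ and $b$ meet in $N$ points. We choose $\eta\subset b$ as in Lemma \ref{lem:surgery} so that
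\begin{equation}\label{eq:gain}
\min(N_1,N_2)+k<N.
\end{equation}
\begin{itemize}
\item If $N\geq5$, every $\eta$ satisfies \eqref{eq:gain}. Some arc of $b$ joining three consecutive intersection points crosses the cutting arcs at most $2|b|/N$ times. It contains an arc $\eta$ of the required kind.
\item If $N\in\{3,4\}$ and two points consecutive on $b$ have the same sign, take $k=1$. This always applies when $N=3$.
\item If $N=4$ and the signs alternate along $b$, the cyclic orders of the four points on $a$ and on $b$ differ, even up to reversal, since the pair is not short. So two points opposite on $b$ are consecutive on $a$. Take $k=2$ with these points as the ends of $\eta$, so that $N_1=1$.
\end{itemize}
Then $|a_1|+|a_2|+|b|\leq\theta(|a|+|b|)$, with $\theta=1+4/N$ if $N\geq5$ and $\theta=3$ otherwise. In both cases $(N-1)^4\theta\leq N^4$. So the induction hypothesis applies to all pairs with intersection number less than $N$ and total length at most $|a_1|+|a_2|+|b|$.

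Rename the curves so that $N_1\leq N_2$. We have $i(a_1,a_2)<N$ and $i(a_2,b)<N$. The terms $\gamma$ of $a_2b$ satisfy $i(a_1,\gamma)\leq k+N_1<N$. Therefore
$$\sigma(a_1a_2)X_b=\sigma(a_1)\sigma(a_2)X_b=\sigma(a_1)\sigma(a_2b)=\sigma(a_1a_2b).$$
Now $a_1a_2=A^*a+\rho$, and $\sigma(\rho)X_b=\sigma(\rho b)$ by induction. Subtracting gives $X_aX_b=\sigma(ab)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $k_0\geq2$ such that every curve of length at most $2r$ has level at most $k_0$. Let $\Lambda$ and $N_0\geq1$ bound the lengths and the pairwise intersection numbers of the multicurves of level at most $k_0$. Put
$$R_0=2\Lambda N_0^4,$$
and let $R\geq R_0$. By Proposition \ref{prop:mult}, $\sigma(uv)=\sigma(u)\sigma(v)$ for all $u,v\in F_{k_0}$. Hence the elements $\sigma(x)$, $x\in\GG$, satisfy the straightening relations. Theorem \ref{thm1} gives a morphism $\Phi:\Sk\to\mathcal{A}_R$ which agrees with $\sigma$ on $F_{k_0}$ and is a section of the natural map $\mathcal{A}_R\to\Sk$.

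It remains to see that $\Phi$ is onto. Its image contains $X_a$ for $|a|\leq2r$. If $2r<|a|\leq R$, a shortest representative of $a$ meets some cutting arc at least three times. Apply Lemma \ref{lem:surgery} with this arc as $b$. Then $|a_1|+|a_2|\leq|a|$, and $a_1$, $a_2$ and the terms of $\rho$ are all shorter than $a$. Since $a_1$ and $a_2$ cross at most twice, $A^*X_a=\sigma(a_1)\sigma(a_2)-\sigma(\rho)$ in $\mathcal{A}_R$. We conclude by induction on $|a|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}\label{sec:humphries}

Let $g\geq3$, $p\leq1$ and $\kk=\mathbb{Q}(A)$. The Humphries curves $c_0,\dots,c_{2g}$ pairwise meet at most once. Their Dehn twists $\tau_j$ generate the mapping class group, and Wajnryb's presentation on these generators has $O(g^2)$ relators \cite{Waj,FM}. Let $\mathcal{T}$ be the free algebra on $X_0,\dots,X_{2g}$. The morphism $\pi:\mathcal{T}\to\Sk$ sending $X_j$ to $c_j$ is onto \cite[Theorem 1.1]{San}.

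Following \cite{San}, define endomorphisms $T_j^\pm$ of $\mathcal{T}$ by $T_j^\pm(X_i)=X_i$ if $i(c_i,c_j)=0$, and
$$T_j^+(X_i)=\frac{AX_jX_i-A^{-1}X_iX_j}{A^2-A^{-2}},\qquad T_j^-(X_i)=\frac{AX_iX_j-A^{-1}X_jX_i}{A^2-A^{-2}}$$
otherwise. With the appropriate sign convention for twists, the skein relation gives $\pi T_j^\pm=\tau_j^{\pm1}\pi$. For a word $w$ in the $\tau_j^{\pm1}$, let $T_w$ be the corresponding composition. Grade $\mathcal{T}$ and $\Sk$ by $H_1(\Sigma;\ZZ/2)$, with $\deg X_j=[c_j]$. Then $\pi$ preserves degrees and $T_w$ sends degree $h$ to degree $w(h)$.

Choose one curve $c$ in each orbit of the mapping class group, and a homogeneous $Y_c\in\mathcal{T}$ with $\pi(Y_c)=c$. For each other curve $a$ of that orbit, choose $w$ with $w(c)=a$ and put $Y_a=T_w(Y_c)$. The relations are the following.
\begin{itemize}
\item[(H1)] $X_iX_j=X_jX_i$ if $i(c_i,c_j)=0$, and otherwise
$$X_j^2X_i-(A^2+A^{-2})X_jX_iX_j+X_iX_j^2+(A^2-A^{-2})^2X_i=0.$$
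\item[(H2)] $T_w(X_i)=X_i$ for each $i$ and each of Wajnryb's relators $w$.
\item[(H3)] $T_w(Y_c)=Y_c$ for each chosen curve $c$, where $w$ runs through words representing generators of the stabilizer of $c$; and $Y_{c_j}=X_j$ for each $j$.
\item[(H4)] The short relation, written in the $Y_a$, for one short pair in each orbit.
\end{itemize}
They are homogeneous and hold in $\Sk$.

There are $O(g)$ orbits of curves, and each stabilizer has $O(g)$ generators \cite[Section 4.4]{FM}. So (H1)--(H3) consist of $O(g^3)$ relations. A neighbourhood of a short pair has one of finitely many shapes and at most six boundary circles. Up to a bounded number of further choices, the orbit of the pair is determined by the genera of the complementary components. These are at most six integers whose sum is prescribed. So (H4) consists of $O(g^5)$ relations.

The next lemma shows that no further relation is needed to make the mapping class group act. Let $I_0$ be the ideal generated by (H1).

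\begin{lemma}\label{lem:inner}
If $x\in\mathcal{T}$ is homogeneous, then $T_j^\pm(x)\in I_0+\mathcal{T}x\mathcal{T}$.
\end{lemma}

\begin{proof}
Put $X=X_j$, and call $X_i$ adjacent if $c_i$ meets $c_j$. By homogeneity, there is an $m$ such that each word $v$ of $x$ contains $l\leq m$ adjacent letters, with $l\equiv m$ modulo $2$. Write $v=v_0X_{i_1}v_1\cdots X_{i_l}v_l$, where the $v_i$ contain no adjacent letter. Define a linear map $\varphi:\kk[y_0,\dots,y_l]\to\mathcal{T}/I_0$ by
$$y_0^{a_0}\cdots y_l^{a_l}\longmapsto X^{a_0}v_0X_{i_1}X^{a_1}v_1\cdots X_{i_l}X^{a_l}v_l.$$
By (H1), $\varphi$ factors through the quotient $D$ by the polynomials
$$y_{i-1}^2-(A^2+A^{-2})y_{i-1}y_i+y_i^2+(A^2-A^{-2})^2\qquad(1\leq i\leq l).$$
Moreover $T_j^+(v)=\varphi(\Theta)$ modulo $I_0$, where $\Theta=\prod_i(Ay_{i-1}-A^{-1}y_i)/(A^2-A^{-2})$.

Put $\eta_s=A^{-2s}\zeta+A^{2s}\zeta^{-1}\in\kk(\zeta)$. Each sequence $s_0=0,s_1,\dots,s_l$ with steps $\pm1$ defines a morphism $D\to\kk(\zeta)$ by $y_i\mapsto\eta_{s_i}$. These $2^l$ morphisms are distinct, and $D$ is free of rank $2^l$ over $\kk[y_0]$, so they are jointly injective. The $i$-th factor of $\Theta$ is sent to $A^{s_{i-1}^2-s_i^2}\zeta^{s_i-s_{i-1}}$. Hence $\Theta$ is sent to $A^{-s^2}\zeta^s$ with $s=s_l$.

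Let $Q\in\kk(\zeta)[y]$ be the Lagrange interpolation polynomial with $Q(\eta_s)=A^{-s^2}\zeta^s$ for $s=-m,-m+2,\dots,m$. It is invariant under $\zeta\mapsto\zeta^{-1}$. For $s\neq s'$,
$$\eta_s-\eta_{s'}=(A^{s'-s}-A^{s-s'})(A^{-s-s'}\zeta-A^{s+s'}\zeta^{-1})$$
has simple zeros at $\zeta=\pm A^{s+s'}$. At such a point the nodes collide only in disjoint pairs, and the two prescribed values agree because $s-s'$ is even. So the poles in Lagrange's formula cancel in pairs. The coefficients of $Q$ are thus polynomials in $\eta_0=\zeta+\zeta^{-1}$, say $Q=\sum q_{ab}\eta_0^ay^b$.

It follows that $\Theta=\sum q_{ab}y_0^ay_l^b$ in $D$. The $q_{ab}$ depend only on $m$, so $T_j^+(x)=\sum q_{ab}X^axX^b$ modulo $I_0$. For $T_j^-$, the element $\Theta$ is replaced by its inverse in $D$, and the same proof applies with the values $A^{s^2}\zeta^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
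Let $I$ be the ideal generated by (H1)--(H4). By Lemma \ref{lem:inner}, the $T_j^\pm$ preserve $I$. By (H1) they induce mutually inverse automorphisms of $\mathcal{T}/I$, and by (H2) these define an action of the mapping class group. By (H3), the map $a\mapsto Y_a\in\mathcal{T}/I$ is equivariant. So (H4) implies all the short relations.

Theorem \ref{thm2}, with $R=\infty$, gives a morphism $\Sk\to\mathcal{T}/I$ sending $a$ to $Y_a$. It is a section of the map induced by $\pi$, and it is onto since $Y_{c_j}=X_j$. Hence it is an isomorphism.
\end{proof}

\subsection{Comparison with previous works}\label{sec:comparison}

The plan of the proof of Theorem \ref{thm1} is that of \cite{Kor}: one finds rewriting rules and checks the independence of the reduced words against the topological basis. The weight filtration and the annulus computations behind Lemma \ref{lem:top} go back to Przytycki and Sikora \cite{PS19}. Bloomquist, Karuo and L\^e \cite{BKL} used Dehn--Thurston coordinates to degenerate $\Sk$ to a monomial algebra. Ayilliath-Kutteri, Farajzadeh-Tehrani and Frohman \cite{AFF} computed intersection numbers with dual curves exactly, and described a graded algebra of $\Sk$ at $A=\pm1$; Lemma \ref{lem:range} is a coarse version of such formulas. Manon \cite{Man} used special trivalent graphs to prove that some commutative algebras of conformal blocks are Koszul. The decomposition into layers is the familiar one from Hibi rings \cite{Hib}.

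Theorem \ref{thm2} is modelled on the presentations of mapping class groups by Gervais and Luo \cite{Ger,Luo}. Surgeries like that of Lemma \ref{lem:surgery} are used in \cite{Luo} and \cite{Bu}. Chen's presentation \cite{Chen} has $O(r^3)$ generators and is not a special case of ours. He remarks that his invertibility hypothesis could in principle be removed. His relations are specified as all the identities of bounded degree in certain subsurfaces, whereas ours are listed.

Relations (H1) and (H2) are those of Santharoubane \cite{San}, who works with the mapping class group modulo its centre. Guu \cite{Guu} showed that they do not suffice. Theorem \ref{thm3} says that adding (H3) and (H4) is enough.

\section{Concluding remarks}

(1) The exponential size of $\GG$ is necessary. A bound of this kind appears in \cite{PS00}; here is a short proof.

\begin{proposition}\label{prop:lower}
Over $\ZZ[A^{\pm1}]$, every generating set of $\Sk$ has at least $2^r-1$ elements, where $r=\dim H_1(\Sigma;\ZZ/2)$.
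\end{proposition}

\begin{proof}
Let $V$ be the $\mathbb{F}_2$-vector space with a basis vector $v_h$ for each nonzero $h\in H_1(\Sigma;\ZZ/2)$, and put $v_0=0$. Make $\mathbb{F}_2\oplus V$ an algebra with $V^2=0$. Send $A$ and the empty link to $1$, a knot of class $h$ to $v_h$, and every other link to $0$. The three links in a skein relation are homologous and have $j$, $j$ and $j+1$ components in some order. So the skein relations are respected, and we obtain a surjection $\Sk\to\mathbb{F}_2\oplus V$. The target needs $\dim V$ generators.
\end{proof}

(2) By \cite[Theorem 1.3]{Kor}, the algebra $\mathcal{L}^{inv}_\omega(\Gamma)$ of gauge invariant observables on a connected ribbon graph is the skein algebra of the thickened graph, with $A=\omega^{-2}$. So Theorems \ref{thm1} and \ref{thm2} give finite presentations of it, and show that it is Koszul with a PBW basis.

\vspace{2mm}
(3) If the empty letter is kept as a generator, Step 3 shows that the Rees algebra $\bigoplus_kF_k$ is Koszul too. For $\kk=\mathbb{C}$ and $A=-1$, the algebra $\Sk$ is the coordinate ring of the $\mathrm{SL}_2$ character variety \cite{PS00,PS19}. This variety therefore has a projective compactification with a Koszul homogeneous coordinate ring, also when $\Sigma$ is closed.

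\vspace{2mm}
(4) Koszulness depends on the generating set, and we prove it only for $\GG$. We do not claim that the constant $6$ in the definition of $\GG$, the bound $R_0$ or the exponent $5$ is optimal. Theorem \ref{thm3} bounds the number of relations but not their length.

\end{document}
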